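\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, hyperref}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\o{\omega}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\T{{\bf T}}
\def\J{{\cal J}}
\def\p{\partial}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}

\begin{document}
\baselineskip=15pt

\begin{center}
{\Large \bf Non-K\"ahler limits of K\"ahler symplectic forms on Calabi-Yau manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
{\footnotesize
On a Calabi-Yau manifold, the K\"ahler property of a symplectic form is known to survive small deformations. It is shown here that it need not survive passage to a limit. Smooth paths of symplectic forms which are K\"ahler except at their endpoint are constructed on simply connected Calabi-Yau 3-folds and on a compact hyperk\"ahler 4-fold. The obstruction comes from the Floer theory of a loop of Lagrangian submanifolds with non-zero Maslov index.}
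\end{abstract}

\section{Introduction}

In 1960, Kodaira and Spencer \cite{KS} proved that small deformations of the complex structure of a compact K\"ahler manifold are again K\"ahler. Soon afterwards, Hironaka found that limits need not be. Both questions can be asked with the roles of the complex and symplectic structures exchanged. Call a symplectic form {\it K\"ahler} if it is compatible with some integrable complex structure. In general this is not an open condition (see e.g. \cite{LN}), but on Calabi-Yau manifolds it is. Fei, Phong, Picard, and Zhang \cite{FPPZ} deduced this for 3-folds from the dynamical stability of the Type IIA flow, and Streets and Tian \cite{ST} obtained it in all dimensions from the symplectic curvature flow.

\medskip
Openness is one half of a method of continuity. If the K\"ahler property were also closed, then every symplectic form in the deformation class of a K\"ahler form on a Calabi-Yau manifold would be K\"ahler, and one could hope to find its complex structure by running a flow. For hyperk\"ahler manifolds this problem was left open by Amerik and Verbitsky, who traced the difficulty to possible non-Hausdorff points of the Teichm\"uller space of symplectic forms \cite[Corollary 1.3, Question 1.4]{AV}. The purpose of this paper is to show that closedness fails, both for holonomy $SU(3)$ and for holonomy $Sp(2)$.

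\medskip
Here are the precise statements. The condition $c_1=0$ always refers to integral cohomology.

\begin{theorem}\label{cy}
Let $(X,\o)$ be a compact K\"ahler 3-fold with $c_1=0$, $b_1=0$ and $b_3\geq 6$. Assume that $X$ contains a submanifold $\Gamma\cong T^2\times S^2$ on which $\o$ is the pull-back of an area form on $T^2$. Then $X$ carries symplectic forms $\o_k$, $k\geq1$, with the following properties.
\begin{itemize}
\item[\rm (a)] $[\o_k]=[\o]$, and there is a smooth path of symplectic forms from $\o$ to $\o_k$ which are all K\"ahler, except for the last one.
\item[\rm (b)] No $\o_k$ is K\"ahler.
\item[\rm (c)] Each $\o_k$ is symplectomorphic to only finitely many of the others.
\end{itemize}
The hypotheses hold for every smooth hypersurface of degree $(2,2,2,2)$ in $(\P^1)^4$, when $\o$ is induced by Fubini-Study forms giving equal areas to the first two factors.
\end{theorem}

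\begin{theorem}\label{hk}
Let $X$ be the generalized Kummer 4-fold of $(\C/\Z[i])^2$, and let $\o$ be the real part of its natural holomorphic symplectic form. Then, for all large $k$, $X$ carries symplectic forms $\o_k$ satisfying {\rm (a), (b), (c)}. In particular, the component of the symplectic Teichm\"uller space of $X$ containing $\o$ is not Hausdorff, and it contains infinitely many points which are not K\"ahler.
\end{theorem}

Both the hypersurfaces and the Kummer 4-fold are simply connected. By (a), neither classical topology nor Gromov-Witten invariants can distinguish $\o_k$ from a K\"ahler form. The radius of stability in \cite[Theorem 2]{FPPZ} must tend to zero along the path in (a), although the forms converge smoothly. By (b), neither of the two flows above can converge to a Ricci-flat K\"ahler structure from initial data with symplectic form $\o_k$.

\medskip
We know of no earlier non-K\"ahler limit of K\"ahler forms on a simply connected Calabi-Yau manifold. Cohomologous forms which are deformation equivalent but not isotopic go back to McDuff \cite{Mc}, and simply connected monotone examples were found recently by Smith and Ward \cite{SW}. Wilson \cite{W} observed that elliptic ruled surfaces, of which $\Gamma$ is a symplectic counterpart, play an exceptional role in symplectic deformations of Calabi-Yau 3-folds. The closest work is Seidel's. We use his observation that a squared Dehn twist becomes trivial when the symplectic form is deformed \cite{Se2}, and his idea of playing grading shifts against Floer cohomology \cite{Se1}. In \cite{Se4} he distinguished mapping tori of such twists by flux, and obtained from them, by blowing up, simply connected manifolds of dimension 28 which are deformation equivalent but not symplectomorphic. Open analogues are due to Kartal \cite{Ka}. In our setting $b_1=0$, so there is no ambient flux to work with.

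\medskip
The proof goes as follows. In \S\ref{twist} we reglue a neighborhood of $\Gamma$, which we call a {\it tube}, by a power of the squared Dehn twist. This gives (a), and it changes a cohomology class attached to the tube, its {\it twisting class}. A tube with non-zero twisting class contains a loop of Lagrangians $L_t$ along which the grading shifts. In \S\ref{discs} we find almost complex structures for which these Lagrangians bound no discs up to a given area. This allows us to work in \S\ref{floer} with classical Floer complexes, without virtual techniques, and to show that $L_t$ has restricted intersection numbers. The key is an estimate which is uniform in the area bound. Combined with the Hodge theory in \S\ref{mono}, it gives the following obstruction.

\begin{theorem}\label{obs}
Let $(X,\o)$ be a closed symplectic 6-manifold with $c_1=0$ and $b_1=0$, containing a tube with non-zero twisting class. Then the group of all symplectomorphisms of $X$ preserves a non-zero isotropic subspace of $H_3(X;\Q)$. If $b_3\geq6$, then $\o$ is not K\"ahler.
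\end{theorem}

The three theorems are proved in \S\ref{app}.

\section{Tubes and twisted symplectic forms}\label{twist}

\subsection{Preliminaries}

Throughout, $(X,\o)$ is a closed connected symplectic manifold of dimension $2r+4$, with $r=1$ or $2$, $c_1=0$ and $b_1=0$. Its canonical bundle has a trivialization $\Theta$, unique up to homotopy. On a Lagrangian, the phase $\frac1\pi\arg\Theta$ takes values in $\R/\Z$ and represents the Maslov class. If this class is divisible by $2N$, a lift of the phase to $\R/2N\Z$ is a {\it $\Z/2N$-grading} \cite{Se1}.

Let $F=T^*S^2=\{(q,p)\in\R^3\times\R^3:|q|=1,\ q\cdot p=0\}$, with $\o_F=\sum dq_j\wedge dp_j$. Let $F_\delta=\{|p|<\delta\}$, and let $\beta$ be the pull-back to $F$ of the area form of $S^2$.

Let $\T=\R^{2r}/\Z^{2r}$, with points denoted by $\zeta$. If $r=1$, it has coordinates $(a,b)$ and form $\o_\T=A\,da\wedge db$ with $A>0$, and we set $B=\T$. If $r=2$, it has coordinates $(a,b,a',b')$ and form $\o_\T=da\wedge db-da'\wedge db'$. We then set $A=1$, and let $B$ be the complement of small balls about the $81$ points with $3\zeta=0$. In both cases $B$ contains the slab and the Lagrangian tori
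\be
\Sigma=\{\tfrac1{12}\leq a\leq\tfrac14\},\qquad
\ell_t=\{a=t,\ a'=\tfrac16\},\qquad \ell'=\{b=0,\ b'=\tfrac16\},
\ee
where primed coordinates are to be ignored if $r=1$.

\begin{definition}
A tube in $X$ is a symplectic embedding of $(B\times F_\delta,\o_\T+\o_F)$. Its core is $\Gamma=B\times S^2$. Its twisting class is the class in $H^1(B;\Z)=H^1(\T;\Z)$ of the ratio of $\Theta$ to the product trivialization. The tube has order $k\geq0$ if this class is $\pm k[da]$.
\end{definition}

We shrink $\delta$ whenever convenient. If $r=1$, every tube has an order after a change of coordinates in $SL_2(\Z)$. A tube contains the Lagrangians
\be
L_t=\ell_t\times S^2,\qquad G=\ell'\times S^2,\qquad G\cdot L_t=\pm\chi(S^2)=\pm2 .
\ee
These have constant phase for a product trivialization. Hence, in a tube of order $k$, the Maslov class of $G$ is divisible by $2k$ and that of $L_t$ vanishes. Moreover, a grading of $L_0$, continued along $L_t$, returns to $L_1=L_0$ shifted by $\pm2k$.

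\subsection{The twisting construction}

\begin{proposition}\label{construct}
Suppose that $\o$ is K\"ahler, that $X$ contains a tube of order $0$, and that the class of $\beta$ extends from the tube to $X$. Then for every $k\geq1$ there is a symplectic form $\o_k$ with a tube of order $k$ and with $[\o_k]=[\o]$, which is joined to $\o$ by a smooth path consisting, except possibly for $\o_k$, of K\"ahler forms.
\end{proposition}

{\it Proof:} We recall the model of \cite[Proposition 1.1]{Se2}. For the appropriate sign of $\beta$, the action of $SO(3)$ on $(F,\o_F+s\beta)$ has moment map $q\times p+sq$. Its norm $(|p|^2+s^2)^{1/2}$ generates the $2\pi$-periodic rotation about the axis $q\times p+sq$. Fix a smooth function $R$ with $R(x)=x$ for $x\leq\frac14$ and $R(x)=0$ for $x\geq\frac12$, and set
\be
R_\delta(x)=\delta R(x/\delta),\qquad H_s=R_\delta\big((|p|^2+s^2)^{1/2}\big),\qquad 0\leq s\leq\delta/8 .
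\ee
The time $2\pi$ map $\phi_s$ of $H_s$ is the identity on $F_{\delta/8}$ and outside $F_{\delta/2}$. It is therefore smooth in all variables up to $s=0$, although $H_s$ is smooth only for $s>0$.

Choose a closed form $\tilde\beta$ on $X$ equal to $\beta$ near $\Sigma\times F_\delta$. By the openness theorem \cite{FPPZ,ST}, $\o^s=\o+s\tilde\beta$ is K\"ahler for $0\leq s\leq s_0$ if $s_0$ is small. Cut $(X,\o^s)$ along $\{a=\frac14\}\times F_\delta$, and glue $(\zeta,x)$ on the side of $\Sigma$ to $(\zeta,\phi_s^k(x))$ on the other side. This gives a smooth family of closed symplectic manifolds $X^s_k$, $0\leq s\leq s_0$.

Let $\chi(a)$ be $0$ near $\frac1{12}$ and $1$ near $\frac14$. For $s>0$, consider the time one map of the Hamiltonian $2\pi k\chi(a)H_s$ on $\Sigma\times F_\delta$. It preserves $a$, it is the identity near $a=\frac1{12}$ and for $|p|\geq\delta/2$, and it equals ${\rm id}\times\phi_s^k$ near $a=\frac14$. So it defines a symplectomorphism $\Psi_s:X_k^s\to(X,\o^s)$.

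Trivialize the family by diffeomorphisms $X\to X^s_k$, starting from $\Psi_{s_0}^{-1}$. We obtain a smooth path of forms $\Omega_s$ on $X$ with $\Omega_{s_0}=\o^{s_0}$, such that $\Omega_s$ is isotopic to $\o^s$ for all $s>0$. Set $\o_k=\Omega_0$. Then $[\o_k]=[\o]$ by continuity. The required path is $\o^s$ followed by $\Omega_s$ in reverse, suitably reparametrized.

Since $\phi_0$ is the identity on $F_{\delta/8}$, the manifold $X^0_k$ contains the tube $B\times F_{\delta/8}$. On $F\setminus S^2\cong(\C^2\setminus0)/\pm1$, the flow of $|p|$ is $y\mapsto e^{\pm it/2}y$, which multiplies $dy_1\wedge dy_2$ by $e^{\pm it}$. Pulling back a trivialization of the canonical bundle of $F$ by the flow of $H_0$, for $0\leq t\leq2\pi k$, thus gives a path of trivializations which is constant outside $F_{\delta/2}$ and is the loop $e^{\pm it}$ near $S^2$. Inserting this path over $\Sigma$ trivializes the canonical bundle of $X_k^0$, and shows that the new tube has order $k$. Q.E.D.

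\subsection{Two examples}\label{examples}

{\it Hypersurfaces of degree $(2,2,2,2)$.} These are simply connected with $c_1=0$ and $b_3=138$, and the smooth ones are all symplectomorphic by Moser's theorem. So it suffices to find a tube in one of them.

In the first two factors, the sphere $\{v=\bar u\}$ is Lagrangian, and the section $g=(u_0v_0+u_1v_1)^2$ does not vanish on it. Let $V$ be a small Weinstein neighborhood of this sphere. Let $\{f=0\}$ be a smooth curve of degree $(2,2)$ in the last two factors. For generic $h$ and small $\epsilon\neq0$, the hypersurface $\{gf+\epsilon h=0\}$ is smooth, and its part over $V$ converges smoothly to $V\times\{f=0\}$ as $\epsilon\to0$. The induced forms are cohomologous and converge to the product form. Moser's argument, on a smaller neighborhood, produces a tube.

\medskip
\noindent{\it The Kummer 4-fold.} Identify $\T$ with $(\C/\Z[i])^2$ by $\zeta_1=a+ia'$, $\zeta_2=b+ib'$, and put $\sigma_\T=d\zeta_1\wedge d\zeta_2$, so that $\Re\sigma_\T=\o_\T$. The manifold $X$ is the Hilbert-Chow resolution of $\{x_1+x_2+x_3=0\}/S_3$, where $x_j\in\T$. It is simply connected and hyperk\"ahler \cite{Be}. Let $I$ be its complex structure and $\sigma$ the holomorphic symplectic form induced by $\frac16\sum x_j^*\sigma_\T$. Then $\o=\Re\sigma$ is a K\"ahler form of a hyperk\"ahler metric, and $[\o]$ is rational.

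Write $(x_1,x_2,x_3)=(\zeta+y,\zeta-y,-2\zeta)$. Over $B$, a neighborhood of the exceptional divisor is the product of $B$ with a neighborhood of the zero section in the resolution $T^*\P^1$ of $\C^2/\pm1$. On it
\be
\sigma=\sigma_\T+d\lambda,
\ee
where $\lambda$ is the holomorphic Liouville form. This is a tube, with $\o_F=d\,\Re\lambda$ and $|p|$ proportional to $|y|^2$. Here $L_t$ and $G$ are holomorphic Lagrangians, so they are special Lagrangian and have Maslov class zero. As $\ell_t$ and $\ell'$ generate $H_1(\T)$, the tube has order $0$.

\medskip
For any tube with $r=1$, the Poincar\'e dual of $\Gamma$ restricts on the tube to the Euler class of the normal bundle, which is a non-zero multiple of $[\beta]$. In the Kummer case the same holds for the exceptional divisor. Thus the class of $\beta$ extends in both cases.

\section{Almost complex structures without discs}\label{discs}

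All almost complex structures are $\o$-tame, and we use the metric $|v|^2=\o(v,Jv)$. We say that $J$ is {\it $E$-good} for a Lagrangian $L$ if there is no non-constant $J$-holomorphic disc with boundary on $L$, and no non-constant $J$-holomorphic sphere meeting $L$, of area at most $E$. By Gromov compactness this is an open condition on $(J,L)$.

\begin{definition}\label{unob}
A tube is unobstructed if there is a family $\J$ of almost complex structures on $X$, connected by smooth paths, such that:
\begin{itemize}
\item[\rm 1).] on the tube, $\zeta$ and $|p|$ are Lipschitz with a constant independent of $J\in\J$;
\item[\rm 2).] for each of the Lagrangians $L_t$, $G$ and each $E$, some $J\in\J$ is $E$-good.
\end{itemize}
\end{definition}

\subsection{The six-dimensional case}

\begin{lemma}\label{six}
If $r=1$, every tube is unobstructed.
\end{lemma}

{\it Proof:} Let $Q(w)=w_1^2+w_2^2+w_3^2$ on $\C^3$, and for $\kappa\geq0$ put
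\be
w_\kappa(q,p)=\rho q+ip/\rho,\qquad 2\rho^2=\kappa+(\kappa^2+4|p|^2)^{1/2}.
\ee
For $\kappa>0$ this is a symplectomorphism of $F$ onto $\{Q=\kappa\}$ taking $S^2$ into $\R^3$. For $\kappa=0$ it collapses $S^2$ and is a symplectomorphism elsewhere. Note that $|p|=|\Re w|\,|\Im w|$. Fix a constant compatible complex structure on $\T$.

\smallskip
{\it Step 1.} Let $\bar X$ be obtained from $X$ by collapsing each sphere $\{\zeta\}\times S^2$, so that $\T\subset\bar X$. Choose $\bar J$ on $X\setminus\Gamma$ equal to the product structure of $\T\times\{Q=0\}$ where $|p|\leq\delta/2$. It extends to the blow-up $\tilde X$ of $\bar X$ along $\T$. Near $\T$, $\Theta$ is homotopic to a nowhere zero function of $\zeta$ times the holomorphic volume form, and the latter extends without zeros to the blow-up. So $c_1(\tilde X)=0$.

A non-constant holomorphic sphere in $\bar X$ must leave the region $|p|\leq\delta/2$, because $\T$ is aspherical and the cone is affine. It meets $\T$ in finitely many points and lifts to $\tilde X$. If $\bar J$ is generic outside that region, the simple spheres underlying these lifts are regular \cite[Chapter 3]{MS}, and so form a moduli space of dimension zero. Hence the set $Z\subset\T$ of points lying on non-constant spheres in $\bar X$ is countable.

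\smallskip
{\it Step 2.} The function $Q$ is a submersion along the shell $\delta/8\leq|p|\leq\delta/4$ of the cone. Extend the maps $w_\kappa$ to a trivialization of $Q$ along this shell over a small disc $\Delta\subset\C$. Use it to glue $(X\setminus\{|p|\leq\delta/8\})\times\Delta$ to the part of $\T\times Q^{-1}(\Delta)$ within the outer boundary of the shell. We get a manifold $W$ with a proper map to $\Delta$, whose fiber is $X$ over $\kappa>0$ and $\bar X$ over $0$.

Patching over the shell, give $W$ an almost complex structure which is standard inside the shell, makes the map to $\Delta$ holomorphic, and restricts to $\bar J$ on $\bar X$. Let $J_\kappa$ be its restriction to the fiber over $\kappa>0$. On $\T\times F_{\delta/8}$ it is the product structure induced by $w_\kappa$, and away from $\Gamma$ it tends smoothly to $\bar J$ as $\kappa\to0$. So $J_\kappa$ is tame for small $\kappa$, and its metric is uniformly comparable with a fixed metric on $W$.

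For small $\theta\in\R^2$, let $g_\theta$ be the translation by $\theta$ on $\T\times F_{\delta/2}$, cut off to the identity outside the tube. The family $\J=\{g_{\theta*}J_\kappa\}$ satisfies 1) on $\T\times F_{\delta/8}$.

\smallskip
{\it Step 3.} A straight closed circle in $\T$ has arbitrarily small translates which miss $Z$. So it suffices to show that, if such a circle $\ell$ misses $Z$, then $J_\kappa$ is $E$-good for $\ell\times S^2$ when $\kappa$ is small.

Otherwise there are non-constant discs or spheres as $\kappa\to0$. In $W$, they have bounded area, and the discs have boundary on the totally real submanifold $\ell\times\R^3$. By Gromov compactness \cite{IS}, a subsequence converges to a stable curve in $\bar X$. This curve meets $\ell\times\{0\}$, and its boundary lies there.

On a disc component, the holomorphic function $w$ vanishes along the boundary. By unique continuation the component lies in $\T$, and it is constant since $\pi_2(\T,\ell)=0$. If there were a non-constant sphere component, then by connectedness one of them would meet $\ell$, which is excluded. So the limit is a point. The original curves then lie in $\T\times\C^3$ for small $\kappa$, where they have area zero, a contradiction. Q.E.D.

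\subsection{The hyperk\"ahler case}

In dimension $8$ spheres cannot be avoided by general position. We use instead an approximate version of the argument by which Solomon and Verbitsky \cite{SV} exclude discs on holomorphic Lagrangians.

\begin{lemma}\label{eight}
For the Kummer 4-fold, the tube of order $k$ in $(X,\o_k)$ is unobstructed.
\end{lemma}

{\it Proof:} Constants $C$ below are independent of $\epsilon$.

\smallskip
{\it Step 1: shrinking the twist.} For $0<\epsilon\leq\delta$, let $\psi_\epsilon$ be the map $\phi_0^k$ defined with $R_\epsilon$ in place of $R_\delta$. Let $Y_\epsilon$ be the corresponding reglued manifold, so that $Y_\delta\cong(X,\o_k)$. The Hamiltonian $2\pi k\chi(a)(R_\delta-R_\epsilon)(|p|)$ vanishes near $\Gamma$. Its time one map defines a symplectomorphism $\Xi_\epsilon:Y_\delta\to Y_\epsilon$ which is the identity near $\Gamma$. This map preserves $a,a',b',|p|$, and changes $b$ by a uniformly Lipschitz function $g(a,|p|)$.

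We have $\psi_\epsilon^*\Re\lambda=\Re\lambda+dh_\epsilon$, where $h_\epsilon$ is a fixed multiple of $|p|R_\epsilon'(|p|)-R_\epsilon(|p|)$ and is supported in $\epsilon/4\leq|p|\leq\epsilon/2$. Over $\Sigma$ put
\be
\lambda_\epsilon=\lambda+\chi(a)(\psi_\epsilon^*\lambda-\lambda)+h_\epsilon\chi'(a)\,da,\qquad \sigma_\epsilon=\sigma_\T+d\lambda_\epsilon,
\ee
and elsewhere put $\lambda_\epsilon=\lambda$, $\sigma_\epsilon=\sigma$. Then $\sigma_\epsilon$ is a closed form on $Y_\epsilon$ whose real part is the symplectic form. It vanishes on $L$, where $L$ is any one of $L_t$, $G$. Also
$$\Xi_\epsilon^*\sigma_\epsilon-\sigma_\delta=d(\Xi_\epsilon^*\lambda_\epsilon-\lambda_\delta-g\,d\zeta_1),$$
and this primitive extends by zero to $Y_\delta$ and vanishes near $\Gamma$. So the period $\sigma(u)=\int_u\Xi_\epsilon^*\sigma_\epsilon$ of a class $u\in H_2(Y_\delta,L)$ is independent of $\epsilon$.

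\smallskip
{\it Step 2: the family $\J$.} Call $J$ {\it quaternionic} if it is compatible with $\Re\sigma$ and anticommutes with $I$. Such structures are the sections of a bundle with contractible fibers, and need not be integrable. For such a $J$, the structure $J^\theta=e^{\theta I}J$ satisfies
\be\label{quat}
\sigma(v,J^\theta v)=e^{i\theta}\,\o(v,Jv).
\ee
Fix a constant quaternionic structure $J_\T$ on $\T$. Fix also one on $F$, denoted $J_F$, which is the flat structure of $\C^2/\pm1$ for $|p|\geq\frac12$. Let $J_{F,c}$ be its image under $p\mapsto cp$.

For $\epsilon\leq\delta/4$, use $J_\T\oplus J_{F,c(\zeta)}$ on the tube of $X$. Here $c(\zeta)$ interpolates, by a fixed cut-off function, between $\epsilon$ on a neighborhood of $\Sigma\cup\ell'\cup\bigcup\ell_t$ and $\delta/2$ near $\p B$. Extend this to a quaternionic structure on $X$, independent of $\epsilon$ outside the tube, and rotate it by a small angle $\theta$. Finally, over $\Sigma$, replace $J^\theta_{F,\epsilon}$ by a path of tame structures, parametrized by $a$, from $J^\theta_{F,\epsilon}$ to $\psi_\epsilon^*J^\theta_{F,\epsilon}$. We take this path constant for $|p|\geq\epsilon/2$, smooth in $\theta$, and obtained by scaling from a path independent of $\epsilon$.

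This defines a tame structure $J_{\epsilon,\theta}$ on $Y_\epsilon$. Let $\J=\{\Xi_\epsilon^*J_{\epsilon,\theta}\}$. The metrics are products on the tube, and the fiber metric at scale $c$ is $c$ times a fixed one. Hence $\J$ satisfies 1).

\smallskip
{\it Step 3: an estimate for periods.} Let $u$ be a $J_{\epsilon,\theta}$-holomorphic sphere, or a disc with boundary on $L$. We claim that
\be\label{period}
|\Im(e^{-i\theta}\sigma(u))|\leq C\sqrt\epsilon\ \o(u).
\ee
Write $J=J_{\epsilon,\theta}$ and $P=\Sigma\times F_\epsilon$, and let $v_F$ be the fiber component of a vector $v$. By (\ref{quat}), $\Im(e^{-i\theta}\sigma_\epsilon)(v,Jv)$ vanishes outside $P$. On $P$ the contribution of $\sigma_\T$ still vanishes, and by scaling the rest is at most $C|v_F|^2+C\sqrt\epsilon|v|^2$ in absolute value.

Choose $f>0$ with $f(x)=1$ for $x\leq1$, with $-\frac12\leq xf'/f\leq0$, and with $f$ proportional to $x^{-1/2}$ for large $x$. Put $\gamma=f(|p|/\epsilon)\Re\lambda_\epsilon$, so that $|\gamma|\leq C\sqrt\epsilon$. Where $|p|\leq\epsilon$ we have $d\gamma=\o_F$. Where $|p|\geq\epsilon$, write $\Re\lambda=|p|\alpha$ and $x=|p|/\epsilon$. Then
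$$d\gamma=f\,\big[(1+xf'/f)\,d|p|\wedge\alpha+|p|\,d\alpha\big].$$
The bracket is at least $\frac12\o_F$ on the complex lines of the flat structure. By scale invariance it is non-negative on $J$-complex lines once $|\theta|$ is below a fixed constant.

Let $\chi_1$ be a fixed cut-off function of $(a,|p|)$, equal to $1$ on $\Sigma\times F_{\delta/2}$ and supported in the part of the tube where $c(\zeta)=\epsilon$. Then
$$d(\chi_1\gamma)(v,Jv)\geq{\bf 1}_P|v_F|^2-C\sqrt\epsilon\,|v|^2 .$$
Since $\gamma$ vanishes along $\Gamma$, the left side integrates to zero over $u$. So the fiber energy of $u$ in $P$ is at most $C\sqrt\epsilon\,\o(u)$, and (\ref{period}) follows.

\smallskip
{\it Step 4: conclusion.} Write $L=\ell\times S^2$. Since $H^2(B\times S^2,L)=H^2(B,\ell)$, every class in $H^2(Y_\delta,L;\R)$ is represented by a form which, near $\Gamma$ and away from $\p B$, is pulled back from $B$. Such a form has bounded norm for all $J\in\J$. Indeed $\zeta$ is uniformly Lipschitz, and elsewhere the structures range over a precompact set. So the curves of area at most $E$, for all $J\in\J$ together, have only finitely many periods.

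These periods have positive real part. Choose $\theta$ so that none of them lies on the line $e^{i\theta}\R$. By (\ref{period}), $\Xi_\epsilon^*J_{\epsilon,\theta}$ is then $E$-good for $L$ when $\epsilon$ is small. Q.E.D.

\section{Estimates along a loop of Lagrangians}\label{floer}

This section is devoted to the following proposition.

\begin{proposition}\label{div}
Consider two unobstructed tubes in $X$, which may overlap. Assume that the first has order $k\geq1$, and let $L_t$ be its loop of Lagrangians. Let $K$ be one of the Lagrangians $L_0$, $G$ of the second, and assume that its Maslov class is divisible by $2N$, $N\geq2$. Then
\be
K\cdot L_0\equiv0\quad{\rm mod}\ \ N/\gcd(N,k).
\ee
\end{proposition}

The idea, in the spirit of \cite{LO,Fu}, is that Floer cohomology with generic local coefficients should be insensitive to flux, and hence periodic with period $2k$. Since our complexes exist only up to a given area, we track their torsion exponents instead (cf. \cite[Chapter 6]{FOOO}).

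\subsection{Truncated Floer complexes}

Let $\Lambda$ be the ring of series $\sum c_jT^{e_j}$ with $0\leq e_j\to\infty$ and coefficients in the field ${\bf F}_2(z_1,\dots,z_r)$. It is a complete valuation ring.

\begin{lemma}\label{alg}
Let $C^*$ be a free $\Z/2N$-graded $\Lambda$-module of finite rank, with a map $d$ of degree one such that $d^2\equiv0$ mod $T^{2E}$. Then
$$H^i(C^*/T^E)\cong\bigoplus_{j=1}^{{\rm rk}\,C^i}\Lambda/T^{\lambda^i_j},\qquad E\geq\lambda^i_1\geq\lambda^i_2\geq\dots\geq0,$$
and the following hold.
\begin{itemize}
\item[\rm 1).] The $\lambda^i_j$ less than $E$ are the exponents less than $E$ of the elementary divisors of $d|_{C^{i-1}}$ and $d|_{C^i}$, taken together.
\item[\rm 2).] If $0\leq l<E$, then $\sum_i(-1)^i\#\{j:\lambda^i_j>l\}=\sum_i(-1)^i{\rm rk}\,C^i$.
\item[\rm 3).] Suppose that the cohomologies of two such complexes are related by maps in both directions whose composites are $T^c$. Then their numbers $\lambda^i_j$, extended by zero to all $j$, differ by at most $c$.
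\end{itemize}
\end{lemma}

{\it Proof:} Let $\lambda$ be the least valuation of an entry of $d$, and suppose $\lambda<E$. After a change of basis, $dx=T^\lambda y$ for two basis vectors $x,y$, and $y$ occurs in the image of no other basis vector. From $d^2\equiv0$, both $dy$ and the $x$-components of $d$ vanish mod $T^{2E-\lambda}$, hence mod $T^E$. The submatrix on the remaining basis vectors still has square zero mod $T^{2E}$. By induction, $C^*/T^E$ splits into pieces $x\mapsto T^\lambda y$ and free pieces with $d=0$. A piece of the first kind contributes $\Lambda/T^\lambda$ in two adjacent degrees. This gives the decomposition, 1) and 2).

For 3), $\#\{j:\lambda^i_j>l\}$ is the minimal number of generators of $T^lH^i$. Over a valuation ring this number does not increase on passing to quotients or finitely generated submodules. Finally, $T^{l+c}H^i$ for one complex is such a subquotient of $T^lH^i$ for the other. Q.E.D.

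\medskip
Fix $E\geq10$ and a structure $J^K$ which is $3E$-good for $K$. Suppose that $L=L_t$ is transverse to $K$, and let $J^L$ be $3E$-good for $L$. Choose $\Z/2N$-gradings, and a generic path $J_\tau$ from $J^K$ to $J^L$. Give $L$ the local system with holonomy $z=(z_1,\dots,z_r)$ around the circles $b$ and $b'$. Let $CF(K,L)$ be the free $\Lambda$-module on $K\cap L$, with
\be
dy=\sum_uT^{\o(u)}z^{m(u)}y'\quad{\rm mod}\ T^{2E}.
\ee
The sum is over the $J_\tau$-holomorphic strips $u(s,\tau)$ of index one between $y$ and $y'$, up to translation, with $u(s,0)\in K$ and $u(s,1)\in L$. The vector $m(u)\in\Z^r$ is the winding of $u(\cdot,1)$, measured by $\rho(b)db$ and $\rho'(b')db'$. Here $\rho,\rho'\geq0$ have integral one and are supported in short intervals which avoid the coordinates of the points of $K\cap L$.

This is the classical Floer theory in which each Lagrangian carries its own almost complex structure along its boundary component; see \cite[\S8]{Se5}, and \cite[\S\S8, 12]{Se3} for the operations. In the moduli spaces of dimension at most one and energy at most $3E$ there is no bubbling. At the boundary it is excluded by goodness. In the interior it is excluded as in \cite{HS}: since $c_1=0$, for generic data the simple spheres sweep out a set of codimension $4$ in the product of $X$ with the space parametrizing the almost complex structures, while the graphs of our curves sweep out a set of dimension at most $3$.

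Therefore $d^2\equiv0$ mod $T^{2E}$, the Leibniz rule for triangles holds, and continuation maps exist. Lemma \ref{alg} defines numbers $\lambda^i_j(K,L)$, and $\sum(-1)^i{\rm rk}\,CF^i=\pm K\cdot L$. By 3) and the usual energy estimate for continuation maps, these numbers do not depend on the path $J_\tau$ between its endpoints. For the same reason they change by at most $4\sup|H|$ when $(K,J^K)$ is moved by the flow of a Hamiltonian $H$ with $\sup|H|\leq2$.

\subsection{Independence of the almost complex structure}

Two good structures on $L$ need not be joined by a path of good ones. We compare them by adjusting the local system until the two objects become isomorphic, a device used for wall-crossing in \cite{CHL}.

\begin{lemma}\label{wall}
The numbers $\lambda^i_j(K,L)$ do not depend on the choice of $J^L$.
\end{lemma}

{\it Proof:} Let $J,J'$ be two choices. Write $L_z$ for $L$ with structure $J$ and holonomy $z$, and $L'_\xi$ for $L$ with structure $J'$ and holonomy $\xi\in(\Lambda^\times)^r$. Let $h$ be a function on $X$ which, near $L\cong T^r\times S^2$, is the pull-back of a sum of perfect Morse functions on the circle and sphere factors. Define $CF(L_z,L'_\xi)$ using the Hamiltonian $\epsilon h$. It is $\Z$-graded since $L$ has Maslov class zero. It has one generator $e$ in degree $0$, and $r$ generators $x_i$ in degree $1$. Counting triangles with input $e$, weighted by area and holonomy, gives a map
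$$\Phi:CF(K,L_z)\to CF(K,L'_\xi).$$
It is a chain map mod $T^E$ provided that $de\equiv0$.

There is an $\hbar>0$ such that, for small $\epsilon$, each strip for $(L,L)$ and each triangle has area either $0$ or at least $\hbar$. Indeed, energy and area differ by $O(\epsilon)$. If the area is less than a small $\hbar$, the mean value inequality keeps the curve in a tubular neighborhood of $L$, with its boundary on $K$ near a single point of $K\cap L$. The area is then zero.

Call the curves of area zero {\it thin}. For small $\epsilon$ they cannot bubble, in any given compact family of almost complex structures, good or not. They therefore define the local Floer theory of $L$, in which we may deform $J'$ to $J$. We use two standard facts about this theory \cite{Fl,Oh,Se3}.

First, the thin complex of $(L,L)$ is defined over ${\bf F}_2[w^{\pm1}]$, where $w_i=\xi_i/z_i$, and it is homotopy equivalent to the Morse complex with these local coefficients. As $h$ is perfect, both differentials vanish at $w=1$. So the equivalence is an isomorphism over the local ring at $w=1$. In the Morse complex, the coefficients of $de$ are units times $w_i-1$. Hence the thin part of $de$ is $\sum P_i(w)x_i$, where $P_i(1)=0$ and $(\p P_i/\p w_j)(1)$ is invertible.

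Second, at $w=1$ the generator $e$ represents the unit. The thin differential on $CF(K,L)$ is zero, so the thin part of $\Phi$ is invertible at $w=1$.

The other terms of $de$ mod $T^{2E}$ are finite in number and divisible by $T^\hbar$. By Hensel's lemma there is a $\xi\equiv z$ mod $T^\hbar$ with $de\equiv0$. For this $\xi$, the chain map $\Phi$ is invertible modulo the maximal ideal, so it is an isomorphism.

It remains to replace $\xi$ by $z$. Each minor of the differential of $CF(K,L'_\xi)$ is a finite sum $\sum f_j(\xi)T^{e_j}$, with distinct $e_j$ and non-zero Laurent polynomials $f_j$ over ${\bf F}_2$. Since $f_j(z)\neq0$, its valuation is $\min e_j$ both at $\xi$ and at $z$. So the elementary divisors agree, and Lemma \ref{alg} applies. Q.E.D.

\subsection{The uniform estimate}

From now on $J^K$ is taken in the family $\J'$ belonging to the second tube. A Hamiltonian diffeomorphism applied to $K$ is applied also to this tube and to $\J'$.

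\begin{lemma}\label{flux}
Suppose that $K$ is transverse to $L_{t_0}$. There are an interval $I$ about $t_0$ and a constant $C$, both independent of $E$, such that the functions $\log(1+\lambda^i_j(K,L_t))$ are $C$-Lipschitz on $I$.
\end{lemma}

{\it Proof:} The set $K\cap L_{t_0}$ is finite, so $K$ misses $L_{t_0}\cap\{b=b_0\}$ for some $b_0$. Take $\rho$ supported near $b_0$. Multiplying $\rho(b)db$ by cut-off functions of $a,a',|p|$, we obtain a 1-form $\eta$ on $X$ whose support is disjoint from $K$. It restricts to $\rho(b)db$ on $L_t$ for $t$ in an interval $I$, which we choose so that transversality holds on its closure.

Using cut-off functions of $\zeta$ and $|p|$ in the second tube, choose $f$ with $f=0$ on $K$ and $f=1$ on the support of $\eta$. By condition 1) of Definition \ref{unob}, $d\eta$ is uniformly bounded for $J\in\J$, and $df$ is uniformly bounded for $J\in\J'$.

Fix $t_*\in I$, and choose $J^L\in\J$ which is $3E$-good for $L_{t_*}$. Take $J_\tau$ in $\J'$ for $\tau\leq\frac13$, equal to a path independent of $E$ and $t_*$ for $\frac13\leq\tau\leq\frac23$, and in $\J$ for $\tau\geq\frac23$. Then perturb it slightly to make it generic. All constants below are independent of $E$ and $t_*$.

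\smallskip
{\it Step 1.} We prove that the first component $m_1$ of $m$ satisfies the reverse isoperimetric inequality (cf. \cite{GS})
\be\label{rev}
|m_1(u)|\leq C\o(u).
\ee
Let $\chi(\tau)$ be $0$ for $\tau\leq\frac13$ and $1$ for $\tau\geq\frac23$. Let $S$ be the set of $s$ such that $u(s,\tau)$ lies in the support of $\eta$ for some $\tau\leq\frac23$. For $s\in S$ the function $f(u(s,\cdot))$ passes from $0$ to $1$ within $[0,\frac23]$. So $\int|\p_\tau u(s,\tau)|^2d\tau\geq1/C$, and hence $|S|\leq C\o(u)$. Applying Stokes' theorem to $\chi\,u^*\eta$ gives
$$|m_1(u)|\leq\Big|\int\chi\,u^*d\eta\Big|+C\int_{S\times[\frac13,\frac23]}|\p_su|\leq C\o(u)+C|S|^{1/2}\o(u)^{1/2},$$
which proves (\ref{rev}).

\smallskip
{\it Step 2.} Let $t$ be close to $t_*$; how close may depend on $E$. Then $J^L$ remains good for $L_t$. By regularity and compactness, the finitely many index one strips $u$ of area at most $2E+1$ continue to strips $u_t$, and these include all the strips which contribute to $CF(K,L_t)$. They are unaffected by the further small perturbation of $J_\tau$ which may be needed for genericity at $t$.

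The derivative of $\o(u_t)$ is $\pm A\int db$, the integral being taken over the boundary on $L_t$. Now $db-\rho(b)db$ is the differential of a function bounded by $1$. Hence
\be\label{area}
\o(u_t)=\o(u)\pm A(t-t_*)m_1(u)+c_t(y)-c_t(y'),\qquad|c_t|\leq A|t-t_*|,
\ee
while $m(u_t)=m(u)$.

Consider a minor of the matrix $D(t)$ formed from these strips. Its size is at most $|K\cap L_{t_*}|$, which is constant on $I$. At $t_*$ it is a sum of distinct monomials $T^ez^m$, and $|m_1|\leq Ce$ by (\ref{rev}). By (\ref{area}), at $t$ these become $T^{e\pm A(t-t_*)m_1+c}z^m$. Here $c$ is the same for all of them, and $|c|\leq C|t-t_*|$. They remain distinct, so no cancellation is created or destroyed.

Let $v_n(t)$ be the least valuation of an $n\times n$ minor of $D(t)$, in a given degree. We have shown that
$$|v_n(t)-v_n(t_*)|\leq C|t-t_*|(1+v_n(t_*)),$$
unless both are infinite. The exponents of the elementary divisors are $l_n=v_n-v_{n-1}$, and $v_n\leq nl_n$. So the same inequality holds for $l_n$, with a larger $C$. By 1) of Lemma \ref{alg} it holds for the $\lambda^i_j$.

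By Lemma \ref{wall}, the functions $\lambda^i_j(K,L_t)$ do not depend on the structure $J^L$ chosen at $t_*$. Thus $\log(1+\lambda^i_j)$ has pointwise Lipschitz constant at most $C$ at every $t_*\in I$, and the lemma follows. Q.E.D.

\subsection{Proof of Proposition \ref{div}}

We may assume that $K$ is transverse to $L_0$. Cover $[0,1]$ by finitely many intervals as in Lemma \ref{flux}, using on each of them an image of $K$ under the flow of a Hamiltonian with $\sup|H|\leq1$. These choices do not depend on $E$.

Write $\lambda^i_j=\lambda^i_j(K,L_0)$. The Lagrangian $L_1$ is $L_0$ with its grading shifted by $\pm2k$. Combining Lemma \ref{flux} with the Hamiltonian estimate, we find $C>1$, independent of $E$, such that
\be\label{loop}
1+\lambda^i_j\leq C(1+\lambda^{i+2k}_j)\qquad\hbox{for all }i,j.
\ee
At most $M=|K\cap L_0|$ of the $\lambda^i_j$ are non-zero. Take $E>C^{M+1}$. One of the intervals $(C^n,C^{n+1}]$, $0\leq n\leq M$, contains none of the numbers $1+\lambda^i_j$. For this $n$, put $h^i=\#\{j:1+\lambda^i_j>C^n\}$.

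By (\ref{loop}), $h^i\leq h^{i+2k}$ for all $i\in\Z/2N$, so equality holds. Thus $h^i$ is invariant under the subgroup generated by $2k$, which preserves parity and has order $N/\gcd(N,k)$. By 2) of Lemma \ref{alg}, $\pm K\cdot L_0=\sum(-1)^ih^i$ is divisible by this order. Q.E.D.

\section{Monodromy of Calabi-Yau 3-folds}\label{mono}

The next statement is a consequence of standard Hodge theory, and is probably familiar to experts.

\begin{proposition}\label{irred}
Let $(X,\o)$ be a compact K\"ahler 3-fold with $c_1=0$, $b_1=0$ and $b_3\geq6$. Then the symplectomorphisms of $(X,\o)$ act irreducibly on $H^3(X;\R)$.
\end{proposition}

{\it Proof:} The canonical bundle is holomorphically trivial, and $h^{0,2}=h^{0,1}=0$ by Serre duality. So $X$ is projective. Embed it in a projective space $\P$. The Euler sequence and Kodaira vanishing give $H^1(T\P|_X)=0$. With the Bogomolov-Tian-Todorov theorem, this shows that the Hilbert scheme is smooth at $X$ and submerses onto the Kuranishi space. So $X$ belongs to a smooth projective family over a smooth connected quasi-projective base ${\cal B}$, with surjective Kodaira-Spencer map at $X$. The monodromy on $H^2=H^{1,1}$ is finite by the Hodge index theorem. Passing to a finite cover of ${\cal B}$, we make it trivial.

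By \cite[Theorem 0.9]{DP}, the K\"ahler cone of the fibers is constant outside a countable union of proper analytic subsets of ${\cal B}$. The class $[\o]$ is K\"ahler on the fibers near $X$, hence on all fibers outside this union. Every loop based at $X$ can therefore be perturbed so that $[\o]$ is K\"ahler along it. Choosing K\"ahler forms along the loop and applying Moser's theorem, we realize its monodromy by a symplectomorphism of $(X,\o)$. It now suffices to show that the monodromy on $H^3(X;\R)$ is irreducible.

We use Deligne's theorem \cite[Proposition 1.13]{De}: a polarizable complex variation of Hodge structure over ${\cal B}$ is a direct sum of sub-variations whose local systems are irreducible, and an irreducible local system underlies at most one such variation, up to a shift of the bigrading.

Let $V\subset H^3(X;\C)$ be the summand which contains $H^{3,0}$. It is flat, so it contains the derivatives of the holomorphic 3-form, and hence $H^{3,0}\oplus H^{2,1}$. If $V=\bar V$, then $V=H^3(X;\C)$ and we are done. Otherwise $V\cap\bar V=0$, so $V=H^{3,0}\oplus H^{2,1}$. Then $V$ and $\bar V$ have Hodge numbers $(1,h^{2,1})$ and $(h^{2,1},1)$. As $h^{2,1}\geq2$, they are not isomorphic as local systems. So they are the only proper non-zero invariant subspaces of $H^3(X;\C)$, and neither is real. Q.E.D.

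\section{Applications in symplectic geometry}\label{app}

{\it Proof of Theorem \ref{obs}.} Choose coordinates in which the tube has order $k\geq1$. Let ${\cal W}\subset H_3(X;\Q)$ be spanned by the classes $[f(L_0)]$, where $f$ runs over all symplectomorphisms. It is invariant, and it is non-zero since $G\cdot L_0=\pm2$.

The image of the tube under $f$ is again a tube of order $k$, and it is unobstructed by Lemma \ref{six}. Since $f'(L_0)$ has Maslov class zero for any symplectomorphism $f'$, Proposition \ref{div} applies to $K=f'(L_0)$ with every $N$. Hence $f'(L_0)\cdot f(L_0)=0$, and ${\cal W}$ is isotropic. In particular ${\cal W}\neq H_3(X;\Q)$. If $b_3\geq6$, Proposition \ref{irred} shows that $\o$ is not K\"ahler. Q.E.D.

\medskip
To distinguish the forms $\o_k$ from one another, we use the following finiteness statement.

\begin{proposition}\label{finite}
The orders of the unobstructed tubes in a given $(X,\o)$ are bounded.
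\end{proposition}

{\it Proof:} For each order $k\geq2$ which occurs, choose a tube, with Lagrangians $L^{(k)}=L_0$ and $G^{(k)}=G$. The subgroup of the middle homology generated by all the $[L^{(k)}]$ is generated by finitely many of them, say for $k=k_1,\dots,k_n$.

Let $N\geq2$ be any order which occurs. By Proposition \ref{div}, each $G^{(N)}\cdot L^{(k_j)}$ is divisible by $N/\gcd(N,k_1\cdots k_n)$. Hence so is $G^{(N)}\cdot L^{(N)}=\pm2$, and $N\leq2k_1\cdots k_n$. Q.E.D.

\medskip
{\it Proof of Theorem \ref{cy}.} The submanifold $\Gamma$ is coisotropic, so it is the core of a tube by the coisotropic neighborhood theorem \cite{Go}. Since $\o$ is K\"ahler, this tube has order $0$ by Theorem \ref{obs}. The class of $\beta$ extends by \S\ref{examples}. Proposition \ref{construct} now gives forms $\o_k$ with tubes of order $k$, and the paths in (a). Theorem \ref{obs} gives (b). Lemma \ref{six} and Proposition \ref{finite} give (c). The hypersurfaces were treated in \S\ref{examples}. Q.E.D.

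\medskip
{\it Proof of Theorem \ref{hk}.} By \S\ref{examples}, Proposition \ref{construct} gives forms $\o_k$ and the paths in (a). Lemma \ref{eight} and Proposition \ref{finite} give (c).

Suppose that $\o_k$ is K\"ahler. A fixed integral multiple of $[\o]$ is then the class of an ample line bundle. Its Hilbert polynomial does not depend on $k$, because $\o_k$ has the same Chern classes as $\o$. Matsusaka's theorem \cite{Ma} says that a fixed power of the line bundle embeds all polarized manifolds with a given Hilbert polynomial. These manifolds therefore lie in finitely many connected smooth projective families. By Moser's theorem, the K\"ahler forms among the $\o_k$ fall into finitely many symplectomorphism classes. By (c), only finitely many $\o_k$ are K\"ahler. This proves (b) for all large $k$.

Finally, the isotopy classes of the forms $\o^s$ in Proposition \ref{construct} converge as $s\to0$ both to the class of $\o$ and to that of $\o_k$. These two classes are distinct by (b). Q.E.D.

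\begin{remark}
{\rm The Dehn twist in a Lagrangian 3-sphere $S$ sends $[L_0]$ to $[L_0]\pm(S\cdot L_0)[S]$. Since ${\cal W}$ is isotropic, $S\cdot L_0=0$. So for the forms $\o_k$ of Theorem \ref{cy}, Lagrangian spheres do not span $H_3(X;\Q)$, whereas on a hypersurface of degree $(2,2,2,2)$ with its K\"ahler form the vanishing cycles do.}
\end{remark}

\begin{remark}
{\rm All our forms vanish on the class of $S^2$. We do not know whether non-K\"ahler forms can fill an open subset of the deformation class of a K\"ahler form on a Calabi-Yau manifold. Nor do we know whether the forms of Theorem \ref{cy} admit Type IIA structures. The construction does not apply to K3 surfaces or to tori.}
\end{remark}

\end{document}
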